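# Upper tails for every fixed hypergraph, and a counterexample to the Liu–Zhao conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an $r$-uniform hypergraph with maximum degree $\Delta\ge2$. We determine the first-order asymptotics of the logarithmic upper tail of the number of copies of $H$ in the binomial random hypergraph, for every $H$ and all $n^{-1/\Delta}\ll p\ll1$. The leading constant is the value of an optimization problem over finite unions of boxes, and it can be computed to any precision. We show that the formula conjectured by Liu and Zhao is false for every $r\ge3$. We also give closed formulas for 2-designs, irregular complete $r$-partite hypergraphs and tight cycles.

## 1. Introduction

Fix $r\ge2$, an $r$-uniform hypergraph ($r$-graph) $H=(V,E)$ with maximum degree $\Delta\ge2$, and $\delta>0$. Let $\mathbb G$ contain each $r$-subset of $[n]$ independently with probability $p$. Let $X$ be the number of injections $V\to[n]$ that map every edge of $H$ to an edge of $\mathbb G$. The upper tail problem asks for the asymptotics of
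$$\mathrm{UT}=-\log\mathbb P\big(X\ge(1+\delta)\mathbb EX\big).$$
The associated variational problem is
$$\Phi=\inf\Big\{\sum_{x\in\binom{[n]}r}I_p(Q(x)):\ t(H,Q)\ge(1+\delta)p^{|E|}\Big\}.$$
Here $Q$ ranges over $[0,1]$-weighted $r$-graphs on $[n]$, $t$ is the homomorphism density, and $I_p(u)=u\log\frac up+(1-u)\log\frac{1-u}{1-p}$.

### Previous results

For graphs, Bhattacharya, Ganguly, Lubetzky and Zhao [BGLZ] determined $\Phi$ for every $H$ when $n^{-1/\Delta}\ll p\ll1$. Following Chatterjee and Dembo [CD], the relation $\mathrm{UT}\sim\Phi$ was proved in this range for connected graphs in [HMS, BB, BK]. See [CHMS] for smaller $p$.

For $r\ge3$ the best results were as follows.

* Liu and Zhao [LZ] proved that $\Phi\asymp n^rp^\Delta\log(1/p)$. They found the constant for cliques and for one 3-graph with four edges, and conjectured a formula for all $H$ [LZ, Conjecture 3.5].
* Cook, Dembo and Pham [CDP] reduced the upper tail of homomorphism counts to $\Phi$ for $p\gg n^{-1/(\Delta+1)}$, with a wider range for some $H$.
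* Cook and Nguyen [CN] confirmed the conjecture for further families. These include the Fano plane, tight cycles of all but finitely many lengths, and complete $r$-partite $r$-graphs that are regular or have a unique smallest part.

### New results

Put $\Omega_0=[0,1]$ and $\Omega_a=[0,\infty)$ for $0<a\le1$. A *type* is a vector $\alpha\in[0,1]^r$ with sum 1. A *mixed hub* is a type $\alpha$ together with *widths* $c_i\in\Omega_{\alpha_i}$. It represents the box $\prod_i[1,\,c_ip^{\Delta\alpha_i}n]$ in $[n]^r$.

A *system* $\mathcal D$ is a finite family of mixed hubs that is closed under permuting the $r$ coordinates. Let $D_\alpha$ be the union of the boxes $\prod_i[0,c_i]$ over the members of type $\alpha$.

As in [LZ], a *labeling* is a function $f:V\to[0,1]$ that vanishes on vertices of degree less than $\Delta$ and has sum 0 or 1 on each edge. Let $E_f$ be the set of edges with sum 1. Write $x_e$ and $f_e$ for restrictions to an edge $e$, and $|\cdot|$ for Lebesgue measure. Define
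$$R_f=\Big\{x\in\prod_{v\in V}\Omega_{f(v)}:\ x_e\in D_{f_e}\text{ for all }e\in E_f\Big\},$$
$$\operatorname{Vol}(\mathcal D)=\sum_\alpha|D_\alpha|,\qquad P(\mathcal D)=\sum_f|R_f|,$$
$$\rho_H(\delta)=\inf\{\operatorname{Vol}(\mathcal D):\ P(\mathcal D)\ge1+\delta\}.$$
Both sums have finitely many nonzero terms, and the zero labeling contributes 1.

The *$k$-hub of width $c$* is the system generated by the type $(\frac1k,\dots,\frac1k,0,\dots,0)$ with widths $(c,\dots,c,1,\dots,1)$. For a graph $H$ and a 1-hub, $P$ is the independence polynomial that appears in [BGLZ].

**Theorem 1.** For every $H$ with $\Delta\ge2$, every $\delta>0$, and $n^{-1/\Delta}\ll p\ll1$,
$$\mathrm{UT}\sim\Phi\sim\frac{\rho_H(\delta)}{r!}\,n^rp^\Delta\log(1/p).$$
Moreover, given $H$ and rational $\delta,\varepsilon>0$, one can compute an $N$ such that restricting to systems with at most $N$ members changes $\rho_H(\delta)$ by at most $\varepsilon$. Consequently $\rho_H(\delta)$ can be computed to any precision.

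For $r\ge3$ the range of $p$ is new even for cliques. It cannot be widened in general: for stars in graphs the formula can fail when $np^\Delta$ is bounded [BK]. We do not claim that the infimum defining $\rho_H$ is always attained.

A system is *compatible* if there is a single function $c$, with $c(0)=1$, such that every member has widths $c_i=c(\alpha_i)$. Let $\rho^{\rm comp}_H(\delta)$ be the infimum over compatible systems. The constant conjectured by Liu and Zhao is defined by this problem with a further restriction to "stable" labelings, so it is at least $\rho^{\rm comp}_H(\delta)$.

**Theorem 2.** For every $r\ge3$ there is a connected $r$-graph $H$ with 17 edges and $\Delta=3$ such that $\rho_H(\delta)<0.89\,\rho_H^{\rm comp}(\delta)$ for all large $\delta$. Hence the Liu–Zhao conjecture is false for every $r\ge3$.

**Theorem 3.**

(a) Let $H$ be a 2-design on $v>r$ vertices, meaning that every pair lies in the same positive number of edges. Let $N_k$ be the number of nonempty vertex sets that meet every edge in 0 or $k$ vertices, and put $s_k=1+\frac{(k-1)(v-1)}{r-1}$. Then
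$$\rho_H(\delta)=\min_{1\le k\le r,\ N_k>0}\binom rk\Big(\frac\delta{N_k}\Big)^{k/s_k}.$$

(b) Let $H$ be complete $r$-partite, with exactly $s<r$ parts of the minimum size $m$. Then $\rho_H(\delta)=r\big((1+\delta/s)^{1/m}-1\big)$.

(c) Let $H$ be the tight cycle of any length $\ell>r$. Put $i_H(a)=\sum_Sa^{|S|}$, summed over the vertex sets $S$ that meet each edge at most once. Then $\rho_H(\delta)=\min\{\delta^{r/\ell},r\beta\}$, where $\beta>0$ solves $i_H(\beta)=1+\delta$.

Parts (b) and (c) settle the cases of these two families left open in [CN].

### Method

The key idea of [BGLZ] is to combine the generalized Hölder inequality with a degree threshold chosen by pigeonhole, so that almost no mass lies near the threshold. We apply this idea to the pointwise mutual information between subsets of an edge.

With such a threshold, approximate independence obeys exact rules, and almost every edge splits canonically into blocks. Almost all relevant copies of subgraphs of $H$ respect these blocks. Contracting the blocks leaves a dense problem on boundedly many scales. The same splitting property provides the union bound needed for the full range of $p$.

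## 2. Preliminaries

We use Finner's inequality [F] in the following form. Let $F\subseteq E$. For each $v\in V$ take a $\sigma$-finite measure space, which is a probability space whenever $\deg_Fv<\Delta$. Then, for nonnegative functions $U_e$,
$$\int\prod_{e\in F}U_e(x_e)\,dx\le\prod_{e\in F}\Big(\int U_e^\Delta\Big)^{1/\Delta}.\tag{1}$$

For a probability space $\mathcal X$, a symmetric $U:\mathcal X^r\to[0,1]$ and $q>0$, put
$$\|U\|=\int U,\qquad t(F,U)=\int_{\mathcal X^V}\prod_{e\in F}U(x_e)\,dx,\qquad Z_q(U)=\sum_{F\subseteq E}q^{-|F|/\Delta}t(F,U).$$
We identify an $r$-graph $G$ on $[n]$ with the indicator of its ordered edges, so that $\|G\|=r!\,e(G)/n^r$.

By (1), $t(F,U)\le\|U\|^{|F|/\Delta}$. Telescoping and (1) also show the following. If $0\le U'\le U$, $\int U^\Delta\le Kq$ and $\int(U-U')^\Delta\le\theta q$, then
$$Z_q(U)-Z_q(U')=O_{H,K}(\theta^{1/\Delta}).\tag{2}$$

Write $\mathbb E_GX=\mathbb E[X\mid G\subseteq\mathbb G]$. Let $Q_G$ have weight 1 on $G$ and weight $p$ on all other $r$-sets. With $q=p^\Delta$,
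$$n^{-|V|}\,\mathbb E_GX\le t(H,Q_G)\le p^{|E|}Z_q(G).\tag{3}$$

If $f$ is a labeling and $f(v)>0$, then $v$ lies in $\Delta$ edges of $E_f$. Hence $|E_f|=\Delta\sum_vf(v)$, and (1) gives
$$|R_f|\le\prod_{e\in E_f}|D_{f_e}|^{1/\Delta}.\tag{4}$$
For $F\subseteq E$ and a permutation-invariant set $\mathcal S$ of types, we also have
$$\sum_{f:\ E_f=F,\ f_e\in\mathcal S\ \forall e\in F}|R_f|\le\Big(\sum_{\alpha\in\mathcal S}|D_\alpha|\Big)^{|F|/\Delta}.\tag{5}$$
To obtain (5) from (1), let the vertices with $\deg_Fv=\Delta$ range over the disjoint union of the relevant spaces $\Omega_a$, and let the others range over $\Omega_0$.

**Lemma 4.** The function $\rho_H$ is continuous, and $0<\rho_H(\delta)\le r\delta$.

*Proof.* Positivity follows from (5), and the 1-hub of width $\delta$ gives the upper bound. For $s\ge1$, *dilate* a system by multiplying each width $c_i$ by $s^{\alpha_i}$. This multiplies $\operatorname{Vol}$ by $s$. It multiplies $|R_f|$ by $s^{\sum_vf(v)}$, which is at least $s$ when $f\neq0$. Thus $\rho_H(\delta)\le\rho_H(s\delta)\le s\rho_H(\delta)$. ∎

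**Lemma 5.** Let $\mathcal D$ be a system, and suppose that $q=p^\Delta\to0$ and $nq\to\infty$. There are $r$-graphs $G$ on $[n]$ with
$$\|G\|\le q\operatorname{Vol}(\mathcal D),\qquad\mathbb E_GX\ge(P(\mathcal D)-o(1))\,n^{|V|}p^{|E|}.$$

*Proof.* Let the ordered edges of $G$ be the tuples $(i_1,\dots,i_r)$ of distinct vertices such that $(i_l/(nq^{\alpha_l}))_l\in D_\alpha$ for some $\alpha$. Each $D_\alpha$ is downward closed, which gives the first bound.

Fix $\xi>0$. For a labeling $f$, consider the injections $\varphi$ with
$$\big(\varphi(v)/(nq^{f(v)})\big)_{v\in V}\in R_f\cap[\xi,\infty)^V.$$
Since $nq\to\infty$ and $q^{\sum_v f(v)}=p^{|E_f|}$, their number is $(|R_f\cap[\xi,\infty)^V|+o(1))\,n^{|V|}p^{|E_f|}$. Each contributes at least $p^{|E|-|E_f|}$ to $\mathbb E_GX$. Since $q\to0$, different labelings give disjoint sets of injections for large $n$. Sum over $f$ and let $\xi\to0$. ∎

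## 3. An inverse form of Finner's inequality

Let $G$ be a nonempty $r$-graph on $[n]$, and put $g=\|G\|$. Let $Y$ be a uniformly random ordered edge. For a $k$-set $A$ contained in $\deg A$ edges, put
$$\mu(A)=\frac{n^k(r-k)!\,\deg A}{r!\,e(G)}.$$
This is the density of $k$ coordinates of $Y$ with respect to the uniform measure on $[n]^k$. In particular $\mu(\emptyset)=1$, $\mu(x)=1/g$ for every edge $x$, and
$$\sum_{|A|=k}k!\,n^{-k}\mu(A)=1.\tag{6}$$
For disjoint subsets $A,B$ of an edge, define
$$\iota(A;B)=\log\frac{\mu(A\cup B)}{\mu(A)\mu(B)}.$$

By a *homomorphism of $F$* we mean a map defined on all of $V$ that sends each edge of $F$ to an edge. The next proof refines the entropy argument of Friedgut and Kahn [FK]. Mutual information was used for the stability of such inequalities in [EFKY].

**Lemma 6.** Let $e,e'\in F\subseteq E$ be distinct edges, and let $L>0$. At most $e^{-L/\Delta}g^{|F|/\Delta}n^{|V|}$ homomorphisms $\varphi$ of $F$ into $G$ satisfy
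$$\iota\big(\varphi(e\cap e');\varphi(e\setminus e')\big)>L.$$

*Proof.* Suppose there are $\beta n^{|V|}>0$ such maps, and let $\varphi$ be uniform among them. Put $S=e\cap e'$ and $T=e\setminus e'$. Let $J$ be the mutual information of $\varphi_S$ and $\varphi_T$. Let $d$, $d_S$ and $d_T$ be the relative entropies of $\varphi_e$, $\varphi_S$ and $\varphi_T$ with respect to the corresponding marginals of $Y$. Since $d_S,d_T\le d$,
$$L<\mathbb E\,\iota(\varphi(S);\varphi(T))=J-d+d_S+d_T\le J+d.$$

Order $V$ so that the vertices of $e'$ come last, and put
$$h_v=\operatorname{Ent}(\varphi_v\mid\varphi_u,\ u<v)-\log n\le0,$$
where Ent is Shannon entropy. Then $\sum_vh_v=\log\beta$. For every edge $a\in F$,
$$\sum_{v\in a}h_v\le\operatorname{Ent}(\varphi_a)-r\log n\le\log g.$$
For $a=e$, the middle expression equals $\log g-d$. For $a=e'$, the left side equals $\operatorname{Ent}(\varphi_{e'}\mid\varphi_{V\setminus e'})-r\log n$. This is at most $\log g-J$, because $S\subseteq e'$ and $T\subseteq V\setminus e'$. Therefore
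$$\Delta\log\beta\le\sum_v\deg_F(v)\,h_v\le|F|\log g-d-J<|F|\log g-L.\qquad∎$$

## 4. The structure theorem

**Theorem 7.** For all $K\ge1$ and $\varepsilon>0$ there are $q_0>0$ and $N$, depending only on $H,K,\varepsilon$, with the following property. If $0<q<q_0$ and $G$ is a finite $r$-graph with $\|G\|\le Kq$, then some system $\mathcal D$ with at most $N$ members satisfies
$$\operatorname{Vol}(\mathcal D)\le\|G\|/q+\varepsilon,\qquad P(\mathcal D)\ge Z_q(G)-\varepsilon.$$

*Proof.* We may assume that $G$ is nonempty. We use the notation of Section 3. The functions $\mu$ and $\iota$ always refer to the original $G$.

Fix $\theta\in(0,1)$, small in terms of $H,K,\varepsilon$. Put $m=\lceil r^2/\theta\rceil$ and $\gamma=m^{-2}$. Choose $M\ge1$ with
$$(2^r+4^r+r\gamma^{-r})e^{-M}\le\theta.$$

**Step 1: an adaptive threshold.** Given $L\ge M$, call an edge $x$ *good* if the following hold for all disjoint $A,B,W\subseteq x$:

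* (G1) $\mu(A)\ge e^{-M}$;
* (G2) $\iota(A;W)\le\iota(A\cup B;W)+M$;
* (G3) $\iota(A;B)\notin(L,3L]$.

For disjoint sets of coordinates $A,B,W\subseteq[r]$, direct summation gives
$$\mathbb E\frac1{\mu(Y_A)}\le1,\qquad\mathbb E\,\frac{\mu(Y_{A\cup B})\,\mu(Y_{A\cup W})}{\mu(Y_A)\,\mu(Y_{A\cup B\cup W})}\le1.$$
By Markov's inequality, (G1) or (G2) fails for at most a $\theta$ fraction of the edges.

The intervals $(3^jM,3^{j+1}M]$ with $0\le j<\lceil3^r/\theta\rceil$ are disjoint, and each edge gives at most $3^r$ values $\iota(A;B)$. So for one such choice $L=3^jM$, condition (G3) fails for at most a $\theta$ fraction of the edges. Fix this $L$. It is bounded in terms of $r$ and $\theta$.

Write $A\perp B$ if $\iota(A;B)\le L$. This relation is symmetric. Within a good edge, (G2) with $A=\emptyset$ shows that $\iota\ge-M$. We also have two exact rules, which are those of ordinary independence [GPP].

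1. If $A\cup B\perp W$, then $A\perp W$. Indeed, $\iota(A;W)\le L+M\le3L$, and (G3) applies.
2. If $A\perp B$ and $A\cup B\perp W$, then $A\perp B\cup W$. Indeed, (G3) applies to
$$\iota(A;B\cup W)=\iota(A;B)+\iota(A\cup B;W)-\iota(B;W)\le3L.$$

Say that $S\subseteq x$ *splits* the good edge $x$ if $S\perp x\setminus S$. The two rules give:

$(*)$ If $S$ splits $x$ and $A\subseteq S$, then $A$ splits $x$ if and only if $A\perp S\setminus A$.

If $S$ and $T$ both split $x$, then $S\cap T\perp S\setminus T$ by rule 1, so $S\cap T$ splits $x$ by $(*)$. The splitting sets therefore form a Boolean algebra. Call its atoms the *blocks* of $x$. By $(*)$, the blocks inside a splitting set $S$ depend only on $S$, and not on $x$.

Let $y_1,\dots,y_k$ be the blocks of $x$. Each $\iota(y_1\cup\dots\cup y_{l-1};y_l)$ lies in $[-M,L]$. Summing over $l$ gives
$$\Big|\sum_l\log\mu(y_l)-\log(1/g)\Big|\le rL.\tag{7}$$
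If $y$ is a block with $|y|\ge2$ and $v\in y$, then $\iota(\{v\};y\setminus\{v\})>3L$ by $(*)$ and (G3). Together with (G1), this gives
$$\mu(y)\ge e^M.\tag{8}$$

**Step 2: boundedly many scales.** The *scale* of a nonempty set $y$ with $\mu(y)>0$ is $\lfloor\log\mu(y)\rfloor$. Let $a_j$ be the sum of $n^{-|y|}\mu(y)$ over all sets of scale $j$. By (6), $\sum_ja_j\le2$. Call $j$ *popular* if $a_j\ge\eta$, where $\eta$ is chosen below. There are at most $2/\eta$ popular scales.

By (7), a good edge with blocks $y_1,\dots,y_k$ satisfies
$$\frac1{e(G)}\le r!\,e^{rL}\prod_ln^{-|y_l|}\mu(y_l).$$
Once $y_2,\dots,y_k$ are given, (7) leaves at most $2rL+2$ possible scales for $y_1$. Sum first over $y_1$ of unpopular scale, and then over the other blocks and $k$. This shows that the fraction of edges that are good and have a block of unpopular scale is at most
$$r\cdot r!\,e^{rL}2^r(2rL+2)\eta.$$
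Choose $\eta=\eta(r,\theta)$ so that this is at most $\theta$.

Next, colour the sets of size at least 2 with $m$ colours. By averaging, there is a colouring $\chi$ for which at most a fraction $r^2/m\le\theta$ of the edges are good and have two nonsingleton blocks of the same colour.

Let $G'$ consist of the good edges whose blocks all have popular scales and whose nonsingleton blocks have distinct colours. We have deleted at most a $4\theta$ fraction of the edges.

Call a homomorphism $\varphi$ of $F$ into $G'$ *coherent* if $\varphi(e\cap e')$ splits $\varphi(e)$ for all $e,e'\in F$. Let $t^{\rm coh}(F)$ be the number of these maps divided by $n^{|V|}$. By (2), Lemma 6 and $e^{-L}\le\theta$,
$$\sum_Fq^{-|F|/\Delta}t^{\rm coh}(F)\ge Z_q(G)-O_{H,K}(\theta^{1/\Delta}).\tag{9}$$

**Step 3: contracting the blocks.** Form a finite measure space $\mathcal X$ with three kinds of points:

* the vertices in $[n]$, each of mass $1/n$;
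* one point for each set $y$ that is a nonsingleton block of an edge of $G'$, of mass $(|y|-1)!\,n^{-|y|}\gamma^{1-|y|}$;
* the $m$ colours, each of mass $\gamma$.

By (6) and (8), the total mass lies between 1 and $1+r\gamma^{-r}e^{-M}+m\gamma\le1+2\theta$.

Encode a singleton block by its vertex. Encode a block $y$ of size $k\ge2$ by the multiset consisting of the point $y$ and $k-1$ copies of $\chi(y)$. In either case, the orderings of the code of a block of size $k$ form a subset of $\mathcal X^k$ of measure $k!\,n^{-k}$.

Encode an edge of $G'$ by the union of the codes of its blocks. If the block sizes are $k_l$, this multiset has $r!/\prod_l(k_l-1)!$ orderings, and their total measure is $r!\,n^{-r}$. Let $U\subseteq\mathcal X^r$ be the set of all orderings of all edge codes. It is symmetric and has measure at most $g$.

We claim that the homomorphisms of $F$ into $U$ have measure at least $t^{\rm coh}(F)$. Let $\varphi$ be coherent. The blocks of $\varphi(e)$ pull back to a partition of each $e\in F$. By coherence and $(*)$, the set $e\cap e'$ is a union of parts in both $e$ and $e'$, and the two partitions agree on it. So they combine into a partition $\Pi$ of $V$, in which the vertices outside $\bigcup F$ are singletons.

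Call $(\Pi,(\varphi(B))_{B\in\Pi})$ the *record* of $\varphi$. At most $\prod_{B\in\Pi}|B|!$ maps have a given record. To each record associate all $\psi\in\mathcal X^V$ whose restriction to each $B\in\Pi$ is an ordering of the code of $\varphi(B)$. These maps are homomorphisms of $F$ into $U$, and their measure is $n^{-|V|}\prod_B|B|!$.

It remains to see that $\psi$ determines the record. If $\psi(v)\in[n]$, then $\{v\}$ is a part, with image $\{\psi(v)\}$. If $\psi(v)$ is a nonsingleton block $y$, take any $e\in F$ containing $v$. The nonsingleton blocks of an edge have distinct colours, so the part of $v$ consists of $v$ and the vertices of $e$ that are sent to $\chi(y)$. Its image is $y$. Every part arises in one of these two ways, which proves the claim.

Normalize $\mathcal X$ to have mass 1. For small $\theta$, the claim and (9) give
$$\|U\|\le g,\qquad Z_q(U)\ge Z_q(G)-\varepsilon/3.$$

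Now partition $\mathcal X$ into *classes*, regarding vertices as 1-sets. There is one class for each pair (size, popular scale), one for the colours, and one for the remaining points. Discard empty classes. By (6), a class of scale $j$ has mass at most $\gamma^{-r}e^{-j}$. Together with (7), this gives a constant $C=C(H,K,\theta)\ge1$ such that:

* there are at most $C$ classes;
* every product of $r$ classes that meets $U$ has measure at most $Cq$.

**Step 4: assigning exponents.** Let $m_j$ be the mass of class $j$. For an $r$-tuple $\tau$ of classes, put $m_\tau=\prod_im_{\tau_i}$. Fix $\zeta\in(0,1)$, small in terms of $H,K,C,\varepsilon$.

Let $\mathcal T$ be the set of tuples $\tau$ whose product meets $U$ and satisfies $m_\tau\ge\zeta q$. Restrict $U$ to these products. This removes measure at most $C^r\zeta q$.

Call class $j$ *large* if $m_j\ge\zeta$. Expand $Z_q(U)$ according to $F$ and to the map $\sigma$ that records the class of each $v\in V$. A nonzero term has $\sigma_e\in\mathcal T$ for all $e\in F$, and it is at most
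$$q^{-|F|/\Delta}\prod_vm_{\sigma(v)}=\prod_{e\in F}\Big(\frac{m_{\sigma_e}}q\Big)^{1/\Delta}\prod_vm_{\sigma(v)}^{\,1-\deg_F(v)/\Delta}.$$
Call such a pair $(F,\sigma)$ *admissible* if $\sigma(v)$ is large whenever $\deg_Fv<\Delta$. Every other term is at most $C^{|E|}\zeta^{1/\Delta}$. By (2) and the choice of $\zeta$, the admissible terms sum to at least $Z_q(G)-2\varepsilon/3$.

Keep only the classes that are large or occur in $\mathcal T$. Consider the cone of vectors $((s_j)_j,z)$ defined by
$$s_j\ge0,\qquad s_j=0\ \text{ for large }j,\qquad\sum_is_{\tau_i}=z\ \text{ for }\tau\in\mathcal T.$$
The vector $((\log(1/m_j))_j,\log(1/q))$ violates each constraint by at most $\log(C/\zeta)$.

Hoffman's theorem [Ho] states that the distance from a point to a nonempty polyhedron is at most a constant times the largest constraint violation, where the constant depends only on the constraint matrix. Only boundedly many matrices can occur here. So the cone contains a point $((s_j)_j,z)$ within sup-distance $C'=C'(r,C,\zeta)$ of our vector.

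For small $q$ we have $z>0$. Give class $j$ the *exponent* $b_j=s_j/z$. Large classes have exponent 0, and the exponents in every $\tau\in\mathcal T$ sum to 1. In particular $b_j\in[0,1]$, and
$$\log(m_jq^{-b_j})=(\log m_j+s_j)+b_j(\log(1/q)-z)\le2C'.$$

Represent each point of class $j$ by an interval in $\Omega_{b_j}$ whose length is $q^{-b_j}$ times its mass. Within each $\Omega_a$, place these intervals consecutively from 0. They fit in $[0,w_a]$, where $w_0=1$ and $w_a=Ce^{2C'}$ for $a>0$.

The set $U$ now becomes a symmetric family $\mathcal D^0$ of measurable sets $D^0_\alpha\subseteq\prod_i[0,w_{\alpha_i}]$. The definitions of Vol and $P$ make sense for such a family, and $\operatorname{Vol}(\mathcal D^0)\le g/q$.

For admissible $(F,\sigma)$, put $f(v)=b_{\sigma(v)}$. If $f(v)>0$, then $\deg_Fv=\Delta$, so every edge of $H$ at $v$ belongs to $F$. Hence $f$ is a labeling with $E_f=F$. The rescaling multiplies measure by $q^{-\sum_vf(v)}=q^{-|F|/\Delta}$. So the term indexed by $(F,\sigma)$ is the measure of a subset of $R_f$. Different admissible pairs with the same $f$ give disjoint subsets. Therefore
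$$P(\mathcal D^0)\ge Z_q(G)-2\varepsilon/3.$$

**Step 5: passing to boxes.** We use compression, as Blekherman and Patel [BP] did for dense homomorphism densities. Let $T$ be the set of exponents together with 0. Both $|T|$ and the $w_a$ are bounded in terms of $H,K,\varepsilon$, and the implicit constants in this step depend only on these parameters.

Take a large integer $h$. For each $a\in T$, sample $h$ independent uniform points of $[0,w_a]$. Index them by $(a,1),\dots,(a,h)$ and give each weight $w_a/h$. Let $\Gamma$ be the $r$-graph on $T\times[h]$ whose edges are the $r$-sets of sample points that lie in $\mathcal D^0$.

The weight of a tuple is the product of the weights of its entries. Let $\operatorname{Vol}(\Gamma)$ be the total weight of the ordered edges. Let $P(\Gamma)$ be the total weight, summed over labelings $f:V\to T$, of the injections that send each $v$ into $\{f(v)\}\times[h]$ and each edge of $E_f$ into $\Gamma$.

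These two quantities have means within $O(1/h)$ of $\operatorname{Vol}(\mathcal D^0)$ and $P(\mathcal D^0)$. Their variances are $O(1/h)$, because disjoint tuples are independent. Fix a sample for which both errors are $O(h^{-1/2})$.

Put $s=\lceil\sqrt h\rceil$. Let $u=(a,i)$ and $u'=(a,j)$ with $j-i\ge s$. To *compress*, replace $u'$ by $u$ in every edge that contains $u'$ but not $u$, unless the resulting set is already an edge. This preserves $\operatorname{Vol}(\Gamma)$.

If $k$ edges move, then $P(\Gamma)$ drops by $O(kh^{-r-1})$. To check this, consider three kinds of injection.

* Those that use neither $u$ nor $u'$ are unaffected.
* Those that use exactly one of them come in pairs, obtained by exchanging $u$ and $u'$. On sets that avoid both vertices, the new links of $u$ and $u'$ are the union and the intersection of the old links. So the number of valid injections in a pair does not decrease.
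* A destroyed injection that uses both must use a moved edge and also the vertex $u$, which lies outside that edge. There are $O(kh^{|V|-r-1})$ such injections, each of weight $O(h^{-|V|})$.

The sum of the second coordinates over all edges is initially $O(h^{r+1})$, and each moved edge lowers it by at least $s$. So repeated compression reaches a $\Gamma$ that no compression changes, and the total loss in $P(\Gamma)$ is $O(h^{-1/2})$.

For each ordered edge $((\alpha_l,i_l))_{l\le r}$ of the final $\Gamma$, take the mixed hub of type $\alpha$ with widths $i_lw_{\alpha_l}/h$. These form a system $\mathcal D$ with at most $(|T|h)^r$ members, and $P(\mathcal D)\ge P(\Gamma)$.

Each $D_\alpha$ is a union of grid cells indexed by vectors $(j_l)\le(i_l)$, where $((\alpha_l,i_l))_l$ is an edge. The cells with two equal indices, or with an index at most $s$, have total volume $O(h^{-1/2})$.

For every other cell, $((\alpha_l,j_l-s))_l$ is an edge. To see this, replace $i_l$ by $j_l-s$ one coordinate at a time, in increasing order of $i_l$. Each new vertex differs from those currently present, so invariance under compression applies. This maps the remaining cells injectively to ordered edges of the same weight. Hence $\operatorname{Vol}(\mathcal D)\le\operatorname{Vol}(\Gamma)+O(h^{-1/2})$.

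Taking $h$ large completes the proof. ∎

**Corollary 8.** Let $q\to0$ along a sequence of $[0,1]$-weighted $r$-graphs $U$ with $\liminf Z_q(U)\ge1+\delta$. Then $\liminf\|U\|/q\ge\rho_H(\delta)$.

*Proof.* For unweighted $r$-graphs, apply Theorem 7 and Lemma 4 along any subsequence on which $\|U\|/q$ is bounded.

For a weighted $U$, sample $n'$ vertices with replacement, and include each $r$-set of samples independently with probability given by $U$. For fixed $U$ and $q$, the edge density and $Z_q$ of this $r$-graph converge in probability to those of $U$ as $n'\to\infty$. Theorem 7 has no condition on the number of vertices, so the weighted case follows. ∎

## 5. Proof of Theorem 1

Write $q=p^\Delta$, $\lambda=\log(1/p)$ and $\rho=\rho_H$. Note that $\mathbb EX\sim n^{|V|}p^{|E|}$. Fix a small $\varepsilon>0$.

### Upper bounds on Φ and UT

Choose a system with $P\ge1+\delta+2\varepsilon$ and $\operatorname{Vol}\le\rho(\delta+2\varepsilon)+\varepsilon$, and take $G$ from Lemma 5. By (3), $Q_G$ is feasible for large $n$, so $\Phi\le e(G)\lambda$.

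For large $n$ we have $\mathbb E_GX\ge(1+\delta+\varepsilon)\mathbb EX$, while $X\le p^{-|E|}\mathbb EX$ always. So the upper tail event has probability at least $\varepsilon p^{|E|}$ conditionally on $G\subseteq\mathbb G$. Hence $\mathrm{UT}\le(e(G)+|E|)\lambda+\log(1/\varepsilon)$.

Both upper bounds follow on letting $n\to\infty$ and then $\varepsilon\to0$.

### Lower bound on Φ

For small $p$ and $0\le u\le1-p$ we have, uniformly in $u$,
$$I_p(p+u)\ge(1-o(1))u\lambda\quad(u\ge\varepsilon),\qquad I_p(p+u)\ge\frac{u^2\lambda}{3\varepsilon}\quad(u<\varepsilon).$$
The first bound follows from $I_p(x)\ge x\lambda-\log2$. For the second, use $I_p(p+u)\ge u^2/(2(p+u))$ when $u\le\sqrt p$. When $u>\sqrt p$, use $I_p(p+u)\ge u\log(u/p)-u\ge u\lambda/3$.

Let $Q$ attain $\Phi$, which is $O(n^rq\lambda)$. Put $U=(Q-p)_+$ and $U'=U\mathbf 1_{U\ge\varepsilon}$. Then $Z_q(U)\ge1+\delta$. Since $\Delta\ge2$, the bounds above give
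$$\|U'\|\le(1+o(1))\frac{r!\,\Phi}{n^r\lambda},\qquad\int(U-U')^\Delta=O(\varepsilon q).$$
By (2), $Z_q(U')\ge1+\delta-O(\varepsilon^{1/\Delta})$. Apply Corollary 8 and let $\varepsilon\to0$.

### Lower bound on UT

We begin with the moment argument of [JOR, HMS]. Let $\ell=\lceil C_0n^rq\lambda\rceil$. Call $G$ a *seed* if $e(G)\le|E|\ell$ and $\mathbb E_GX\ge(1+\delta-\varepsilon)\mathbb EX$.

Expand $X^\ell$ as a sum over sequences of $\ell$ copies of $H$. If $\mathbb G$ contains no seed, then a sequence contributes only if none of its initial unions is a seed. Summing over the last copy first, and iterating, gives
$$\mathbb E\big[X^\ell\,\mathbf 1_{\text{no seed}}\big]\le\big((1+\delta-\varepsilon)\mathbb EX\big)^\ell.$$
By Markov's inequality, for a large constant $C_0$,
$$\mathbb P\big(X\ge(1+\delta)\mathbb EX\big)\le e^{-\rho(\delta)n^rq\lambda}+\mathbb P(\mathbb G\text{ contains a seed}).\tag{10}$$

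*Every seed has many edges that split.* Let $G$ be a seed and put $g=\|G\|$. By (3), $Z_q(G)\ge1+\delta-\varepsilon-o(1)$. So $g=\Omega(q)$ by (1), and $g=O(\lambda q)$ by definition.

Put $\Lambda=\lambda^{\Delta(|E|+1)}$. Let $G^-$ consist of the edges of $G$ that have a partition into nonempty sets $A,B$ with
$$\deg A\cdot\deg B\ge e(G)/\Lambda,\tag{11}$$
where degrees are taken in $G$. We claim that $Z_q(G^-)=Z_q(G)-o(1)$. Consider each nonempty $F\subseteq E$.

* If some edge of $F$ meets no other edge of $F$, then $t(F,G)\le g^{1+(|F|-1)/\Delta}=o(q^{|F|/\Delta})$.
* Otherwise each $e\in F$ meets some other $e'\in F$. Every nontrivial partition $A,B$ of an edge of $G\setminus G^-$ has
$$\iota(A;B)=\log\frac{\binom r{|A|}e(G)}{\deg A\cdot\deg B}>\log\Lambda.$$
So Lemma 6 gives $t(F,G)-t(F,G^-)\le|E|\Lambda^{-1/\Delta}g^{|F|/\Delta}=o(q^{|F|/\Delta})$.

These estimates prove the claim, uniformly over seeds. By Corollary 8, for large $n$ every seed satisfies
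$$e(G^-)\ge k:=\big\lceil(1-\varepsilon)\rho(\delta-\varepsilon)n^rq/r!\big\rceil.$$

*These edges lie in one of few small sets.* Put $d=(\log n)^3$. The *fingerprint* of $G$ records $e(G)$ and lists, with their degrees, all sets $A$ such that $1\le|A|<r$ and $\deg A\ge d$.

There are at most $2^re(G)/d$ listed sets, and each takes $O(\log n)$ bits to describe. Since $\lambda\le\log n$ and $n^rq\ge n$, the number of fingerprints of seeds is $\exp(o(n^rq))$.

Call a vertex *heavy* if its degree is at least $e(G)/(\Lambda d)$. For large $n$ this threshold exceeds $d$, so all heavy vertices are listed. Let $\mathcal C$ consist of

* all $r$-sets $A\cup B$, where $A,B$ are listed and satisfy (11), and
* all $r$-sets that contain a heavy vertex.

The fingerprint determines $\mathcal C$. Also $G^-\subseteq\mathcal C$: if (11) holds and $\deg B<d$, then every vertex of $A$ is heavy.

The degrees of all sets sum to at most $2^re(G)$, so at most $4^r\Lambda e(G)$ pairs satisfy (11). There are at most $r\Lambda d$ heavy vertices. Moreover $d=(\log(nq)+\Delta\lambda)^3=O(nq\lambda^3)$. Hence
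$$|\mathcal C|\le4^r\Lambda e(G)+r\Lambda d\,n^{r-1}\le\lambda^{O(1)}n^rq.$$

If $\mathbb G$ contains a seed, then it contains $k$ members of one of these sets $\mathcal C$. Since $k\asymp n^rq$, we have $\binom{|\mathcal C|}k\le\lambda^{O(k)}$. Therefore
$$\mathbb P(\mathbb G\text{ contains a seed})\le e^{o(n^rq)}\lambda^{O(k)}p^k=e^{-(1-o(1))k\lambda}.$$
Insert this in (10) and let $\varepsilon\to0$. This completes the proof of the asymptotic formula.

### Computability

Take a system with $P\ge1+\delta$ and $\operatorname{Vol}\le\rho(\delta)+\varepsilon\le r\delta+1$. Apply Lemma 5, then (3), then Theorem 7 with $K=r\delta+1$. This gives a system with at most $N$ members, $\operatorname{Vol}\le\rho(\delta)+2\varepsilon$ and $P\ge1+\delta-2\varepsilon$. Dilating by $\delta/(\delta-2\varepsilon)$ makes it feasible, at an extra cost of $O_{r,\delta}(\varepsilon)$.

All constants in the proof of Theorem 7 are computable, including the Hoffman constants of the finitely many integer matrices. So $N$ is computable.

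A system with at most $N$ members has finitely many possible patterns of equalities among its exponents and 0. Whether a pattern occurs is a linear feasibility question. Once the pattern and the ordering of the widths are fixed, Vol and $P$ are explicit polynomials in the widths. The restricted infimum can therefore be computed to any precision by Tarski's decision procedure for the real field. ∎

## 6. Proof of Theorem 2

Take vertices $a_1,a_2,a_3$, $b_1,\dots,b_4$, $c_1,\dots,c_5$, $d_1,d_2$ and the following 17 sets.

| Group | Sets |
|---|---|
| 1 | $a_3b_3c_5$ |
| 2 | $b_1d_1,\ b_2d_2$ |
| 3 | $a_1a_2d_1,\ a_1a_2d_2,\ a_1a_3d_1,\ a_2a_3d_2$ |
| 4 | $c_1c_3,\ c_1c_4,\ c_2c_3,\ c_2c_4,\ c_3c_4,\ c_1c_5,\ c_2c_5$ |
| 5 | $b_1b_2b_4,\ b_1b_3b_4,\ b_2b_3b_4$ |

Extend each set to an $r$-set using new vertices of degree 1. The resulting $r$-graph $H$ is connected, and all 14 named vertices have degree 3.

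**There is exactly one labeling with $E_f=E$.** The new vertices have label 0. Group 4 is a connected graph that contains a triangle, so every $f(c_i)=1/2$. Group 5 forces $f(b_1)=f(b_2)=f(b_3)=\beta$ and $f(b_4)=1-2\beta$ for some $\beta$. Groups 2 and 3 then give $f(d_i)=1-\beta$ and $f(a_i)=\beta/2$. Finally, group 1 gives $\beta=1/3$.

So the labels of the $a_i,b_i,c_i,d_i$ are $\frac16,\frac13,\frac12,\frac23$ respectively. Call this labeling $f^*$. By (5), every system of volume $W$ satisfies
$$|R_{f^*}|\le P\le|R_{f^*}|+2^{17}\max(1,W)^{16/3}.\tag{12}$$
Put $u=\binom r3$, $w=\binom r2$ and $\kappa=17^{-17}u^{-8}w^{-9}$.

**Compatible systems.** Let $a,b,c,d$ be the widths at the exponents $\frac16,\frac13,\frac12,\frac23$. If $|R_{f^*}|>0$, then the types of all five groups are present. Their permutation orbits have volumes
$$v_1=6u\,abc,\quad v_2=2w\,bd,\quad v_3=3u\,a^2d,\quad v_4=w\,c^2,\quad v_5=u\,b^3,$$
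and $\sum_iv_i\le W$. Also $|R_{f^*}|=a^3b^4c^5d^2$. The weighted AM–GM inequality, with weights $(5,4,2,5,1)/17$, gives
$$|R_{f^*}|^3=\frac{v_1^5v_2^4v_3^2v_4^5v_5}{6^5\,2^4\,3^2\,u^8w^9}\le\frac{5^5\,4^4\,2^2\,5^5}{6^5\,2^4\,3^2}\,\kappa W^{17}\le9000\,\kappa W^{17}.\tag{13}$$

**A better system.** Use the same five orbits, but give the first one the widths $(\vartheta a,b,c)$, where $\vartheta\le1$. All widths at exponent 0 remain 1. Now $v_1=6u\vartheta abc$. Only the range of the vertex $a_3$ is reduced, so $|R_{f^*}|=\vartheta a^3b^4c^5d^2$.

Choose the parameters so that
$$(v_1,\dots,v_5)=(3,3,3,6,2)\,W/17.$$
The last four equations determine $a,b,c,d$. The first then gives
$$\vartheta^2=\frac{v_1^2v_2}{24\,v_3v_4v_5}=\frac1{32},$$
so indeed $\vartheta\le1$. This system has volume $W$, and
$$|R_{f^*}|^3=\frac{v_1^3v_2^3v_3^3v_4^6v_5^2}{6^3\,2^3\,3^3\,u^8w^9}=4\cdot3^9\,\kappa W^{17}=78732\,\kappa W^{17}.\tag{14}$$

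The constant in (14) is more than 8 times the one in (13). By (12),
$$\limsup_{\delta\to\infty}\frac{\rho_H(\delta)}{\rho_H^{\rm comp}(\delta)}\le8^{-1/17}<0.89.\qquad∎$$

The disproof of the conjecture uses only the upper bound on $\Phi$, so it is independent of Theorem 7.

## 7. Proof of Theorem 3

Fix a system of volume $W$. Let $a_k=|D_\alpha|$ for $\alpha=(\frac1k,\dots,\frac1k,0,\dots,0)$, and write $a=a_1$.

**(a)** Suppose every pair lies in $\nu$ edges. Then $H$ is regular, with $\Delta=\nu(v-1)/(r-1)>\nu$. If $f(x)>0$, summing the labels over the edges at $x$ gives
$$\Delta=(\Delta-\nu)f(x)+\nu\sum_yf(y).$$
So $f$ is constant on its support $S$. The nonzero labelings are therefore exactly the functions $\mathbf 1_S/k$, where $S\ne\emptyset$ meets every edge in 0 or $k$ vertices. The same identity gives $|S|=s_k\ge k$.

By (4),
$$P\le1+\sum_kN_ka_k^{s_k/k},\qquad\sum_k\binom rka_k\le W.$$
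The bound on $P$ is convex in $(a_k)$, so it is maximized when only one $a_k$ is nonzero. The corresponding $k$-hub attains it.

**(b)** If some label equals 1, then $f$ is the indicator of a subset of one smallest part. By (4), these labelings and the zero labeling contribute at most $1+s((1+a)^m-1)$.

Labels within a part differ by integers. So every other labeling is constant on parts. It is described by a type $\alpha$ supported on the $s$ smallest parts, and it contributes at most $|D_\alpha|^m$.

The permutation orbit of such a type has some size $h\ge r$, since the type has both zero and nonzero entries. At most a fraction $s/r$ of the orbit is supported on the smallest parts. An orbit of total volume $b$ therefore contributes at most $\frac srh(b/h)^m\le s(b/r)^m$. Summing over orbits gives
$$P\le1+s\big((1+a)^m-1\big)+s(W/r-a)^m\le1+s\big((1+W/r)^m-1\big).$$
The 1-hub attains this bound.

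**(c)** Here $V=\mathbb Z_\ell$, the edges are the intervals of length $r$, and $\Delta=r$. Comparing consecutive edges shows that $f(i+r)-f(i)$ is an integer. So if one edge has only integer labels, then all labels are integers.

By (4), the integer labelings contribute at most $i_H(a)$. Every other labeling has $E_f=E$ and uses no permutation of the type $(1,0,\dots,0)$. By (5),
$$P\le i_H(a)+(W-ra)^{\ell/r}.$$
The right side is convex in $a\in[0,W/r]$, so its maximum is at an endpoint. The two endpoint values are attained by the $r$-hub and the 1-hub. ∎
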